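\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ee}{\mathbf e}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\slope}{slope}

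\begin{document}
\title{Joyce invariants for surfaces in Calabi--Yau threefolds and mock modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the S-duality conjecture for the Joyce invariants of an ample linear system on a compact Calabi--Yau threefold, when each member has rational double points or splits into two rigid surfaces crossing normally. The generating functions are mock modular forms, with exactly the completion predicted by string theory.
\end{abstract}

\section{Introduction}

Joyce introduced invariants that count semistable objects in a Calabi--Yau category. On a Calabi--Yau threefold they became the generalized Donaldson--Thomas invariants of \cite{JS}. Mellit and Okada \cite{MO} computed Joyce invariants for the multiples of a spherical class on a K3 surface. They found that one of the generating functions is built out of mock theta functions, and left open what lies beyond this case.

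String theory makes a precise prediction for threefolds. Sheaves supported on surfaces are D4-D2-D0 branes, and by S-duality their generating function should be modular when the surface cannot break \cite{MSW,GSY}. When it can break, Alexandrov, Banerjee, Manschot and Pioline \cite{ABMP,AP} predict a mock modular form, whose completion is written in terms of the pieces. In this paper we prove that prediction for a family of cases in which the surface moves and does break.

Let $X$ be a smooth complex projective threefold with $K_X\cong\cO_X$ and $H^1(\cO_X)=0$. Let $\cL$ be an ample line bundle, $D=c_1(\cL)$, and $|\cL|\cong\bP^g$ with $g\ge1$. Give $\Lambda=H^2(X,\Z)/\mathrm{torsion}$ the form $D\cdot x\cdot y$, and let $\rho$ be its rank. Curve classes then lie in $\Lambda^\vee\subset\Lambda_\Q$. A sheaf of rank zero and determinant $\cL$ has Mukai vector $(0,D,Q,-N)$ with $Q\in\Lambda^\vee+D/2$. For a general slope stability condition $\sigma$, let $J^\sigma(Q,N)$ be the Joyce invariant of these sheaves, and put
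\[
h^\sigma_Q(\tau)=\sum_N J^\sigma(Q,N)\,q^{N+Q^2/2},\qquad q=\ee(\tau)=e^{2\pi i\tau},\quad v=\operatorname{Im}\tau .
\]
The conjecture concerns the \emph{attractor} condition, which has polarization $D$ and $B$-field $Q$. For this condition we write $h_Q$.

\begin{defin}
The system $|\cL|$ is \emph{mild} if its general member is smooth and every member is one of the following:
\begin{itemize}
\item a normal surface with at worst rational double points;
\item a union $Y_1\cup Y_2$ of two smooth surfaces with $H^1(\cO_{Y_i})=H^2(\cO_{Y_i})=0$, whose classes are not proportional, and which meet transversally in a curve $C$.
\end{itemize}
\end{defin}

There are finitely many reducible members, and for each of them $C$ has genus $g\geq2$. We write $e(\cdot)$ for topological Euler numbers.

\begin{thm}\label{thm:main}
Let $|\cL|$ be mild. Then $h_Q$ depends only on $Q$ modulo $\Lambda$. Put
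\[
\wh h_Q=h_Q+\sum_{Y_1\cup Y_2\in|\cL|}\ \sum_{\lambda_1,\lambda_2}
(-1)^\delta R(\delta)\,\frac{q^{(Q^2-\lambda_1^2-\lambda_2^2)/2}}{\eta^{e(Y_1)}\eta^{e(Y_2)}},
\qquad
R(\delta)=\frac1{4\pi}\int_{\frac{v}{g-1}}^\infty \frac{e^{-\pi\delta^2u}}{u^{3/2}}\,du .
\]
Here $\lambda_i\in\Pic Y_i-\frac12K_{Y_i}$, the images of $\lambda_1$ and $\lambda_2$ in $X$ add up to $Q$, and $\delta=\lambda_1\cdot C-\lambda_2\cdot C$. Then $\wh h$ is a vector-valued modular form of weight $-1-\rho/2$:
\begin{align*}
\wh h_Q(\tau+1)&=\ee\Bigl(\frac{Q^2}2+\frac{c_2(X)\cdot D}{24}\Bigr)\wh h_Q(\tau),\\
\wh h_Q(-1/\tau)&=\frac{(-1)^g(-i\tau)^{-1-\rho/2}}{\sqrt{|\Lambda^\vee/\Lambda|}}
\sum_{Q'\bmod\Lambda}\ee\bigl(-(Q-\tfrac D2)\cdot(Q'-\tfrac D2)\bigr)\,\wh h_{Q'}(\tau).
\end{align*}
\end{thm}

The series $\sum q^{-\lambda_i^2/2}\eta^{-e(Y_i)}$ generates the Joyce invariants of the rigid surface $Y_i$. So this is the completion of \cite{ABMP}, with the weight and multiplier system recalled in \cite[\S2]{AGMP}. If there is a reducible member, then $\wh h$ is not holomorphic, since all terms with the same $|\delta|$ have the same sign. This case does occur.

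\begin{cor}\label{cor:ex}
Let $\Z/3$ act on both factors of $\bP^2\times\bP^2$ with weights $(0,1,2)$. Let $X$ be the quotient of a general hypersurface given by an invariant form of bidegree $(3,3)$, and let $\cL$ be the descent of $\cO(1,1)$. Then $|\cL|\cong\bP^2$ is mild, with three reducible members. Hence $h$ is a mixed mock modular form of weight $-2$ with a non-holomorphic completion.
\end{cor}

For $g=2$, as in this example, the shadows are those found by Mellit and Okada. Indeed, the sums of $R(\delta)q^{-\delta^2/4}$ over even and over odd $\delta$ are $-2R_1(2\tau)$ and $-2R_3(2\tau)$, where $R_1$ and $R_3$ are the functions that complete the series $\mathcal J_{-2}$ in \cite{MO}.

Let us compare with earlier work. Gholampour and Sheshmani \cite{GS} proved modularity for the fiber class of a nodal K3 fibration. Sheshmani \cite{Sh} recently treated the hyperplane class of the quintic, by computing Behrend functions at the singular points of the sections. In both cases no member is reducible and the result is an ordinary modular form. The hyperplane system of a general quintic is mild \cite[Theorem H]{Sh}, so our argument gives another proof of its modularity. Mock modularity is known for certain rigid surfaces, such as $\bP^2$ in rank two. For ample classes on compact threefolds with $H^1(\cO_X)=0$, it has been tested on finitely many coefficients \cite{AFKP,AFKPS}. To our knowledge it had not been proved in any such case.

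Theorem \ref{thm:main} comes from a formula that holds for every general $\sigma$. Put
\[
\vartheta=\sum_{n\in\Z}y^nq^{n^2/2},\qquad \cD=y\frac{\partial}{\partial y},\qquad
\wh\Psi=\vartheta^{2g-2}\Bigl(\cD^2\log\vartheta-\frac1{4\pi v}\Bigr)^g,
\]
and let $\wh\Psi_d$ be the coefficient of $y^d$ in the expansion on $|y|=1$. For a reducible member $S$, put $\Pi_S=\Pic Y_1\oplus\Pic Y_2$ with its intersection form, and $c=(C,-C)$. We will see that $\sigma$ selects one \emph{stable} class from each coset of $\Z c$ in $\Pi_S-D/2$. Let $\Pi^\sigma_S(Q)$ be the set of stable classes whose image in $X$ is $Q$. Let $e=D^3+c_2(X)\cdot D$ be the Euler number of a smooth member.

\begin{thm}\label{thm:formula}
Let $|\cL|$ be mild and let $\sigma$ be general. Then
\[
\eta^e\,h_Q^\sigma=I_Q+\sum_{S\ \mathrm{reducible}}\ \sum_{\lambda\in\Pi_S^\sigma(Q)}q^{(Q^2-\lambda^2)/2}\,\wh\Psi_{\lambda\cdot c}.
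\]
Here $I_Q$ is independent of $\sigma$ and is a polynomial in $1/v$ with holomorphic coefficients. It depends only on $Q$ modulo $\Lambda$, and $\eta^{-e}I$ obeys the transformation laws of Theorem \ref{thm:main}.
\end{thm}

The idea is to twist the sheaves by a small class in $H^2(S,\cO_S)$. As in the twistor argument for curves on K3 surfaces, a general twist removes most of the geometry. Here it removes all the members with rational double points, so no Behrend function has to be computed there. What remains is a Noether--Lefschetz count on smooth members, governed by the theta series of Kudla and Millson \cite{KM}, and a count on each reducible member, which we compute exactly. The first count has a modular anomaly coming from the reducible members, and it cancels the quasi-modular anomaly of the second. Over one-dimensional bases such boundary terms were found by Greer \cite{Gr} and Garc\'ia \cite{Ga}; we need them over a base of dimension $g$. The poles of $\wh\Psi$ then give the mock term, by the mechanism of Zwegers \cite{Zw} and Dabholkar--Murthy--Zagier \cite{DMZ}.

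We do not prove the conjecture for all linear systems. Members that are non-reduced, as for twice the hyperplane class of the quintic, and members with moving components or with three or more components, are not covered.

\section{Definitions}

From now on $|\cL|$ is mild and $m=g-1$. By Kodaira vanishing, every member $S$ has $H^1(\cO_S)=0$ and $h^2(\cO_S)=g$. If $S=Y_1\cup Y_2$, the Mayer--Vietoris sequence shows that $C$ is connected and that $H^2(\cO_S)=H^1(\cO_C)$. Dually, the tangent space of $|\cL|$ at $S$ is $H^0(K_S)=H^0(K_C)$. So $C$ has genus $g$, and $c^2=D\cdot C=2m>0$.

\subsection{Stability conditions}

A condition $\sigma=(H,B)$ consists of an ample class $H$ and a class $B\in H^2(X,\Q)$. It gives two-dimensional sheaves the slope
\[
\slope(F)=\frac{H\cdot(\ch_2F-B\ch_1F)}{H^2\cdot\ch_1F}.
\]
We call $\sigma$ \emph{general} for $Q$ if no rank one sheaf on a component $Y_i$ has the slope of the class $(D,Q)$. Since $Y_i$ is not proportional to $D$, this holds after a small change of $B$. The attractor condition is $(D,Q)$, perturbed in this way if necessary. For general $\sigma$, semistable sheaves are stable and form a projective scheme $M$. By \cite{Th,Be},
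\[
J^\sigma(Q,N)=\deg[M]^{\rm vir}=e(M,\nu),
\]
the Euler number weighted by the Behrend function $\nu$.

On an integral member every torsion-free sheaf of rank one is stable. A stable sheaf $F$ on $S=Y_1\cup Y_2$ is invertible at the generic point of $C$, for otherwise it would contain, with finite colength, a direct sum of sheaves on $Y_1$ and $Y_2$. So every stable sheaf is invertible on its support outside finitely many \emph{special} points.

For $F$ on $Y_1\cup Y_2$, let $\ell_i$ be the reflexive hull of $F|_{Y_i}$, and put $\lambda=(\ell_1,\ell_2)-D/2$. The hull $F^{\vee\vee}$ glues $\ell_1$ to $\ell_2$ by a rational section of $\ell_1\otimes\ell_2^{-1}$ on $C$. Let $d_p$ be its order at $p$, with $d_p=0$ off $C$, and put $l_p=\frac12|d_p|+\operatorname{length}(F^{\vee\vee}/F)_p$. Riemann--Roch gives
\begin{equation}\label{eq:RR}
Q=\lambda_1+\lambda_2,\qquad N=-\frac{\lambda^2}2-\frac e{24}+\sum_pl_p,\qquad \lambda\cdot c=\sum_pd_p .
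\end{equation}
The same formula for $N$ holds for $F=I_Z\otimes\ell$ on a smooth member, with $\lambda=\ell-D/2$.

The sheaf $F$ is stable exactly when $\slope(\ell_1(-C))<\slope(F)<\slope(\ell_1)$. This selects one class from each coset of $\Z c$. For $\sigma=(D,Q)$ and $d=\lambda\cdot c$, the three slopes are $(d-m)/(D^2Y_1)$, $0$ and $(d+m)/(D^2Y_1)$. So for the attractor condition the stable classes have $|d|\le m$.

\subsection{Modular forms}

Put $y=\ee(z)$ and $\phi=\prod_{n\geq1}(1-q^n)=q^{-1/24}\eta$. The triple product formula reads
\begin{equation}\label{eq:triple}
\vartheta=\frac{\phi}{Z},\qquad Z=\prod_{j\ge0}\frac1{(1+yq^{j+1/2})(1+y^{-1}q^{j+1/2})}.
\end{equation}
Let $\Psi=\vartheta^{2m}(\cD^2\log\vartheta)^g$, with coefficients $\Psi_d$ on $|y|=1$. The transformation law of $\vartheta$ shows that $\cD^2\log\vartheta-1/(4\pi v)$ is elliptic of weight two. Hence $\wh\Psi$ has index $m$ with respect to $z\mapsto z+1$ and $z\mapsto z+\tau$, and
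\begin{equation}\label{eq:Psi}
\wh\Psi(z/\tau,-1/\tau)=(-1)^g(-i\tau)^{m+2g}\,\ee(mz^2/\tau)\,\wh\Psi(z,\tau).
\end{equation}

\subsection{Twisted sheaves}

Let $E\to|\cL|$ be the bundle with fiber $H^2(\cO_{S_b})$ at $b$. For $\alpha\in E_b$, an \emph{$\alpha$-twisted sheaf} on $S_b$ is glued from local analytic sheaves, with the cocycle condition twisted by $\exp(2\pi i\alpha)$. Since $H^1(\cO_{S_b})=0$, the choice of a cocycle for $\alpha$ does not matter. The twist is topologically trivialized, so Mukai vectors and stability make sense.

On a smooth member, $\alpha$-twisted line bundles correspond to classes $\ell\in H^2(S,\Z)$ with $\ell^{0,2}=\alpha$. On $Y_1\cup Y_2$, a stable twisted sheaf is given by $\ell_1$, $\ell_2$ and its stalks at the special points. The only relation is that $\ell_1|_C-\ell_2|_C-\sum d_pp$ is the image of $\alpha$ in $\Jac C$.

We use the following standard tools for complex spaces, with Borel--Moore homology in place of Chow groups.
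\begin{itemize}
\item A simple sheaf with compact support has a convergent universal deformation \cite{ST}. On a Calabi--Yau threefold it carries a symmetric obstruction theory given by $\Ext^1$ and $\Ext^2$ \cite{Th}. Both are constructed by gluing local resolutions. They apply to a holomorphic family of twists, which only multiplies the cocycle condition by a scalar function.
\item Local perfect obstruction theories with the same obstruction sheaf and obstruction classes define a virtual class, which is compatible with Gysin maps \cite{BF,CL,Lee}. For a symmetric theory on a compact space its degree is the $\nu$-weighted Euler number \cite{Be}. See \cite{KL} for the analytic setting.
\item If $\C^*$ acts on a scheme and preserves a symmetric obstruction theory, and the fixed locus is smooth at $F$, then $\nu(F)=(-1)^{\dim T_F}$ \cite{LQ}.
\end{itemize}

\subsection{The Kudla--Millson form}

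Let $S$ be a smooth member. By the Lefschetz theorem, $\Lambda$ is primitive in the unimodular lattice $H^2(S,\Z)/\mathrm{torsion}$. Its complement $L$ is even, of rank $e-2-\rho$, and has $2g$ positive directions. Let $P$ be the tautological bundle on the space of oriented positive $2g$-planes in $L_\R$, with the connection given by projection. The period map pulls $P$ back to $E$, and the projection of a class $\lambda$ to $P$ becomes $\lambda^{0,2}$.

Let $U$ be the Mathai--Quillen Thom form of $P$ with Gaussian $e^{-2\pi v|x|^2}$. Explicitly, take an oriented frame with connection matrix $\Gamma$ and curvature $\mathsf R$, and let $\varrho_V$ be this Gaussian probability density, with covariance matrix $V$. Then
\begin{equation}\label{eq:MQ}
U=\varrho_V(x)\sum_I\pm\Pf\bigl((\mathsf RV)_I\bigr)\,(dx+\Gamma x)^{I^c},
\end{equation}
where $I$ runs over the even subsets of $\{1,\dots,2g\}$ and the sign is that of the shuffle $(I,I^c)$. Put
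\[
\cK_Q=\sum_\lambda q^{(Q^2-\lambda^2)/2}\,\lambda^*U,
\]
summed over the $\lambda\in H^2(S,\Z)-D/2$ that project to $Q$. This closed form is the theta series of Kudla and Millson \cite{KM,Br}. It transforms with weight $(e-2-\rho)/2$ under the Weil representation of $L(-1)$. The discriminant forms of $L(-1)$ and $\Lambda$ agree, and the signature of $L(-1)$ is its rank minus $4g$. So $\eta^{-e}\cK$ obeys the transformation laws of Theorem \ref{thm:main}.

The monodromy near a member with rational double points is finite. So the period map extends over these members on a finite branched cover of $|\cL|$ with neat monodromy group. We work on such a cover when needed, and divide all integrals by its degree.

\section{Proofs}

We begin with the periods near a reducible member $S$. We use $H^0(K_C)$ for local coordinates $b$ on $|\cL|$. Let $j_1,\dots,j_{2g}$ be a basis of $H^1(C,\R)=H^1(\cO_C)$ that is orthonormal for the principal polarization, with $j_{2a}=ij_{2a-1}$.

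\begin{lemma}\label{lem:periods}
Let $S_b$ be a smooth member near $S$.
\begin{enumerate}
\item[(a)] The group $J=H^1(C,\Z)$ embeds in $H^2(S_b,\Z)$. It is isotropic and orthogonal to $\Lambda$. The quotient $J^\perp/J$ consists of the triples $(\ell_1,\ell_2,a)\in\Pi_S\times\Z^{2m}$ with $\sum a_i=(\ell_1,\ell_2)\cdot c$, modulo $(C,-C,(1,\dots,1))$. The square of a triple is $\ell_1^2+\ell_2^2-\sum a_i^2$.
\item[(b)] As $b=t\omega\to0$, the $(0,2)$-part of such a class tends, modulo $J$, to $\ell_1|_C-\ell_2|_C-\sum a_iz_i\in\Jac C$. Here the $z_i$ are the zeros of $\omega$.
\item[(c)] Let $f^i\in P$ be defined by $(f^i,j_k)=\delta^i_k$. Then, uniformly for $|\omega|=1$,
\[
f^{2a-1}+if^{2a}=\Xi_a(\omega)-\frac{\log t}{2\pi}\,(j_{2a-1}+ij_{2a})+o(1),
\]
with $\Xi_a$ real analytic on the cover.
\end{enumerate}
\end{lemma}

\begin{proof}
Blow up the point $S$ of $|\cL|$; the exceptional divisor is $|K_C|$. Near $C$ the family has the equation $x_1x_2=t\,\omega_t(w)$ with $\omega_0=\omega$. Blow up $Y_2\times|K_C|$ in the total space. The equation becomes $x_1x_2=t$ along the double curve, and the other singularities are of type $A$. They have a simultaneous resolution on the cover. We obtain a semistable family with central fibers $S'=Y_1\cup Y_2'$, where $Y_2'$ is the blow-up of $Y_2$ at the $z_i$.

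The collapsing map $S_b\to S'$ and the Mayer--Vietoris sequence give exact sequences
\begin{gather*}
\Z\to H^2(S',\Z)\to H^2(S_b,\Z)\to H^1(C,\Z),\\
0\to H^1(C,\Z)\to H^2(S',\Z)\to\Pic Y_1\oplus\Pic Y_2'\to\Z .
\end{gather*}
In the first, $1$ goes to the class of $\cO(Y_2')$, and the last map is the pairing with $J$. This proves (a). The image of a class of $S'$ in $H^2(\cO_{S'})/J=\Jac C$ is the obstruction to gluing the two line bundles along $C$, which is (b). By the Picard--Lefschetz formula, the logarithm of the monodromy in $t$ is the intersection form of $C$, up to sign. So (c) is the nilpotent orbit theorem \cite{Sc}; the sign is the one for which $(f^i,f^i)>0$.
\end{proof}

We use the $j_i$ to trivialize $E$ near $S$, so that $\lambda^{0,2}$ has the coordinates $x^i(\lambda)=(f^i,\lambda)$. The matrix $G=((f^i,f^k))$ equals $2T+O(1)$, where $T=-\frac1{2\pi}\log|b|$. So the positive definite form $2\lambda_P^2-\lambda^2$ on $L_\R$ is $O(1/T)$ on $J$. By the Cauchy--Schwarz inequality,
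\begin{equation}\label{eq:far}
2\lambda_P^2-\lambda^2\geq \mathrm{const}\cdot T\qquad\text{for }\lambda\in L^\vee\setminus J^\perp .
\end{equation}
In particular, classes outside $J^\perp$ with a given square have periods that tend to infinity.

Let $s$ be a general smooth section of $E$, equal to a constant $s_0$ near each reducible member. Define the Noether--Lefschetz series
\[
\Phi_Q=\sum_\lambda q^{(Q^2-\lambda^2)/2}\,\#\{b:\lambda^{0,2}=s(b)\},
\]
where $\lambda$ runs as in $\cK_Q$ and solutions are counted with signs. The limits in Lemma \ref{lem:periods}(b) fill subsets of $\Jac C$ of dimension less than $g$. So each coefficient counts finitely many solutions, all on smooth members. Proposition \ref{prop:KM} will show that it does not depend on $s$.

\medskip
Our first task is to compare $\Phi_Q$ with the Joyce invariants. Fix $(Q,N)$, and consider all stable twisted sheaves with this Mukai vector, for all $\alpha\in E$.

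\begin{prop}\label{prop:vir}
There is a neighborhood $\wt M$ of $M$ in the space of stable twisted sheaves that is proper over a neighborhood $E'$ of the zero section of $E$. It has a virtual class of dimension $g$, whose pull-back to the zero section is $[M]^{\rm vir}$. The formal germ of $\wt M$ at $F$ is the fiber product, over $|\cL|$, of the deformation spaces of the stalks of $F$ at its special points.
\end{prop}

\begin{proof}
Given a member $S$, choose $g+1$ general points $p_i$ off $S$, and let $X^\circ$ be their complement. The residues at the $p_i$ give classes $(a_i)\in H^2(X^\circ,\cO)$ for $\sum a_i=0$. They form a space $A\cong\C^g$. If $f_b$ is the equation of $S_b$, then $(a_i)$ pairs with $f\in H^0(\cL)/f_b=H^0(K_{S_b})$ to give $\sum a_if(p_i)/f_b(p_i)$. So $A\to E_b$ is an isomorphism for $S_b$ near $S$.

Hence, locally on $|\cL|$, our objects are the sheaves with compact support in $X^\circ$ twisted by elements of $A$; the point $b$ is their Fitting support. They form a complex space with a symmetric obstruction theory relative to $A$. It is Hausdorff, because a nonzero map between stable sheaves of the same class is an isomorphism. The preimage $M$ of the zero section is compact, so $\wt M$ and $E'$ exist.

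The absolute obstruction theory has virtual dimension $g$, and its obstruction space is the cokernel of $H^2(\cO_S)\to\Ext^2(F,F)$. We have $\mathcal End\,F=\cO_S$, also in families, because $F$ is invertible outside a finite set. So this cokernel is $H^2$ of the complex $\tau_{\ge1}R\mathcal Hom(F,F)$. Away from the special points this complex is $K_S[-1]$. Near a special point $F$ is an ordinary module, determined up to an isomorphism that is unique up to a unit. Thus neither the obstruction sheaf nor the obstruction classes depend on how the twist is extended from $S$ to $X^\circ$. The local theories therefore define a virtual class. Its pull-back to $\alpha=0$ is the class of the usual theory on $M$.

Finally, take deformations of the stalks over a given deformation of $S$, and extend them by the structure sheaf away from the special points. The gluing maps of $F$ lift, uniquely up to units. The failure of the cocycle condition then defines the deformation of $\alpha$. As $H^1(\cO_S)=0$, the resulting twisted sheaf is unique.
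\end{proof}

\begin{lemma}\label{lem:all}
After shrinking $E'$, the space $\wt M$ contains every stable sheaf of class $(Q,N)$ on a smooth or reducible member that is twisted by a point of $E'$.
\end{lemma}

\begin{proof}
Near a point $(b_0,0)$ of $E$, these sheaves are covered by finitely many connected families, each containing a punctured holomorphic arc that tends to $(b_0,0)$. On smooth members, the families consist of the $I_Z\otimes\ell$ over the branches of the graphs of $\ell^{0,2}$. The square of $\ell$ is bounded below by \eqref{eq:RR}, so finitely many $\ell$ occur. To see this, use a simultaneous resolution if $S_{b_0}$ is normal, and use Lemma \ref{lem:periods} and \eqref{eq:far} if it is reducible. On a reducible member, \eqref{eq:RR} leaves finitely many possibilities for $\lambda$ and for $\sum l_p$, so the sheaves form finitely many algebraic families over $\Jac C$.

Since $\wt M$ is proper over $E'$, it meets each family in an open and closed subset. So it is enough to show that the arc has a limit in $M$. The sheaves on the arc extend coherently over the center. For algebraic families this is clear. For $I_Z\otimes\ell$, the class $\ell$ extends to the central fiber of the resolved or semistable model, so the twisted line bundle extends, and we push it forward. Langton's elementary modifications \cite{La} make the limit stable. It is untwisted, so it lies in $M$.
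\end{proof}

Let $\cZ$ be the image of the virtual class of $\wt M$ in $E'$. It has dimension $g$, and it is supported on the analytic set $\alpha(\wt M)$.

\begin{prop}\label{prop:split}
For a reducible member $S$, let $m_S(Q,N)$ be the multiplicity of the fiber $E_S$ in $\cZ$. Then
\[
h^\sigma_Q=\eta^{-e}\,\Phi_Q+\sum_{S\ \mathrm{reducible}}\sum_Nm_S(Q,N)\,q^{N+Q^2/2}.
\]
\end{prop}

\begin{proof}
A twisted sheaf on a normal member gives a twisted line bundle on the minimal resolution, which has the same $H^2(\cO)$. So only countably many $\alpha$ occur over each normal member. Hence $\alpha(\wt M)$ has dimension at most $g$, and $\cZ$ is an analytic cycle. The part of $\alpha(\wt M)$ over the singular normal members has dimension less than $g$, and does not contribute.

Over the smooth members, $\wt M$ is the union of the relative Hilbert schemes $\Hilb^n$ over the graphs of the $\lambda^{0,2}$, where $N=n-\lambda^2/2-e/24$. It is smooth, and its obstruction space is $\Ext^1_S(F,F\otimes K_S)$, the cotangent space of $\Hilb^n(S)$. So each graph occurs in $\cZ$ with multiplicity $e(\Hilb^nS)$. The only other components of $\cZ$ are the fibers $E_S$.

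By Proposition \ref{prop:vir}, $J^\sigma(Q,N)$ is the intersection number of $\cZ$ with the zero section, and hence with a small section $s$. Now use G\"ottsche's formula $\sum e(\Hilb^nS)q^{n-e/24}=\eta^{-e}$.
\end{proof}

\medskip
Next we compute $m_S$ for a reducible member $S$. Fix a general small $\alpha\in E_S$, and regard it as an element of $A$. The slice of $E$ that it defines meets $\cZ$ near $S$ only in $E_S$, and transversally. Let $M^\alpha$ be the part of $\wt M$ over this intersection point, with the complex structure cut out by the slice. It is compact and has a symmetric obstruction theory, so
\[
m_S=e(M^\alpha,\nu).
\]
Write $\Def F_p$ for the deformation space of a stalk on the fixed surface $S$.

\begin{lemma}\label{lem:rigid}
For $F\in M^\alpha$ we have $\nu(F)=(-1)^g\prod_p\nu(\Def F_p)$.
\end{lemma}

\begin{proof}
Since $\alpha$ is general, it gives a regular value of every map $(p_i)\mapsto\sum d_ip_i$ from $C^k$ to $\Pic C$. So no nonzero $\omega\in H^0(K_C)$ vanishes at all the points with $d_p\neq0$.

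We first show that $M^\alpha$ lies over $b=0$ as a complex space. Take a deformation of $F$ over an Artin local ring with maximal ideal $\mathfrak m$, and let $\mathfrak b$ be the ideal generated by the coordinates of $b$. By Nakayama's lemma we may assume $\mathfrak m\mathfrak b=0$. Near $p\in C$ the support is then $x_1x_2=\omega(w)$, where $\omega\in\mathfrak b\otimes H^0(K_C)$ is the coordinate $b$. It is enough to prove $d_p\,\omega(p)=0$.

Put $u=x_1+x_2$, and push the sheaf forward to the $(u,w)$-plane. We get a perfect complex on a polydisc, with the endomorphism $x_1$. The trace of $x_1$ times the Atiyah class lies in $H^1(\Omega^1)$ of the polydisc, so it vanishes. Let us compute its restriction to the punctured polydisc. There the sheaf is a line bundle on the double cover, trivial over $u\ne0$ and over $w\neq0$. Over $uw\ne0$ the cover has two sheets, $x_1=u-\omega/u$ and $x_1=\omega/u$. Let $g_1$ and $g_2$ be the transition functions on them. The class is represented by the cocycle
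\[
u\,d\log g_1+\frac{\omega}{u}\,d\log(g_2/g_1).
\]
Multiply by $du$ and take the residue at $u=w=0$. The first term gives zero, since the winding number of $g_1$ in $w$ is constant. In the second term only the $g_i$ modulo $\mathfrak m$ matter, and it gives $\pm d_p\,\omega(p)$. This proves the claim.

By Proposition \ref{prop:vir}, the germ of $M^\alpha$ is now a fiber of the twist map $\prod_p\Def F_p\to H^1(\cO_C)$. Choose $g$ points with $d_p\ne0$ that impose independent conditions on $H^0(K_C)$. Translating their stalks along $w$ gives a formal action of $\C^g$ on $\prod_p\Def F_p$. The derivative of the twist along this action is the derivative of $\sum d_pp\in\Pic C$, which is invertible. So $\prod_p\Def F_p\cong M^\alpha\times\C^g$ as germs, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:local}
Integrate $\nu(\Def F_p)\,y^{d_p}q^{l_p}$ over all stalks at $p$, with respect to the Euler number. The result is $1/\phi$ for $p\notin C$, and it is the series $Z$ of \eqref{eq:triple} for $p\in C$.
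\end{lemma}

\begin{proof}
The first case is the punctual Hilbert scheme of a smooth surface. In the second case, the answer depends only on the germ $x_1x_2=0$, so we may use another threefold. Take the quotient of $\cO_{\bP^1}(-1)^{\oplus2}$ by $\Z/3$, acting with weights $(1,-1)$, and resolve it crepantly. The exceptional divisor is a union of two ruled surfaces meeting along $\bP^1$, and it has $H^1(\cO)=H^2(\cO)=0$. So $\Def F_p$ is the germ of the moduli space of this threefold at a sheaf $F$ whose only special point is $p$.

The fiberwise torus $\C^*$ preserves the volume form and acts on $(x_1,x_2,w)$ with weights $(1,-1,0)$. Only its fixed points contribute to the integral. A fixed stalk is a graded module $\bigoplus_{j\in\Z}F_j$, with each $F_j$ free of rank one over $\C\{w\}$. After a shift of the grading, the maps $x_1\colon F_j\to F_{j+1}$ and $x_2\colon F_{-j}\to F_{-j-1}$ are nonzero for $j\ge0$, and the opposite maps vanish. The nonzero maps vanish to orders $a_j$ and $b_j$, almost all zero. These numbers are arbitrary and determine the stalk, and
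\[
d_p=\sum_j(a_j-b_j),\qquad l_p=\sum_j(j+\tfrac12)(a_j+b_j).
\]
The same description holds in families. So the fixed locus is locally a product of symmetric powers of the $w$-line, and it is smooth of dimension $\sum(a_j+b_j)$.

It remains to show that the moving part of $\Ext^1(F,F)$ has even dimension; then $\nu=(-1)^{\sum(a_j+b_j)}$, and the sum is $Z$. In equivariant K-theory, $F$ is $\ell_1(-C)+\ell_2$ plus multiples of $\cO_p$ with various weights. The Euler form of $\cO_p$ with itself vanishes, because $w$ has weight zero. Its Euler form with $\ell_1(-C)+\ell_2$ vanishes too, because near $p$ this is the class of a divisor with an invariant equation. The remaining terms come from $R\Gamma(\cO_{Y_i})$, $R\Gamma(C,\ell_1\otimes\ell_2^{-1})$ and their duals, and they have weight zero. So for $k\neq0$ the weight $k$ parts of $\Ext^1(F,F)$ and $\Ext^2(F,F)$ have the same dimension. By Serre duality, the weights $k$ and $-k$ then occur equally often in $\Ext^1(F,F)$.
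\end{proof}

To assemble the stalks we use a version of Macdonald's formula \cite{Ma}. Write $Z=\sum z_{d,l}y^dq^l$. Consider finite sets of points of $C$ with labels $(d_p,l_p)$, and give such a set the weight $\prod z_{d_p,l_p}$. Fix $d=\sum d_p$ and $l=\sum l_p$, and integrate the weight along the fibers of the map $\sum d_pp$. This gives a constructible function $\varphi_{d,l}$ on $\Pic^dC$. Let $c_*$ be the Chern--Schwartz--MacPherson class, and let $\Theta$ be the principal polarization.

\begin{lemma}\label{lem:mac}
We have
\[
\sum_{d,l}y^dq^l\int c_*(\varphi_{d,l})\,e^{\epsilon\Theta}=Z^{-2m}\,(1+\epsilon\,\cD^2\log Z)^g .
\]
\end{lemma}

\begin{proof}
Write $\log Z=\sum c_{d,l}y^dq^l$, and expand $Z=\exp(\log Z)$ at each point. This writes $\varphi$ as the sum, over $k$ and over the labels, of $\frac1{k!}\prod_ic_{d_i,l_i}$ times $u_*1_{C^k}$, where $u(p_1,\dots,p_k)=\sum d_ip_i$. As $c_*$ commutes with $u_*$, we must compute $\int_{C^k}c(TC^k)\,u^*e^{\epsilon\Theta}$.

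In a symplectic basis of $H^1$ we have $e^{\epsilon\Theta}=\prod_{a=1}^g(1+\epsilon\,\xi_a\xi_a')$, and $u^*\xi=\sum_id_i\xi^{(i)}$. A term survives only if $\xi_a$ and $\xi'_a$ fall on the same factor of $C^k$, and different $a$ fall on different factors. Each such factor contributes $\epsilon d_i^2$, and each of the other factors contributes $e(C)=-2m$. Summing gives the formula.
\end{proof}

\begin{prop}\label{prop:vertical}
We have
\[
\sum_Nm_S(Q,N)\,q^{N+Q^2/2}=\eta^{-e}\sum_{\lambda\in\Pi^\sigma_S(Q)}q^{(Q^2-\lambda^2)/2}\,\Psi_{\lambda\cdot c}.
\]
\end{prop}

\begin{proof}
By Lemmas \ref{lem:all}, \ref{lem:rigid} and \ref{lem:local}, the special points on $C$ contribute $(-1)^g$ times the general value of $\varphi_{d,l}$. This general value is the coefficient of $\epsilon^g$ in Lemma \ref{lem:mac}. So they contribute $Z^{-2m}(-\cD^2\log Z)^g=\phi^{-2m}\Psi$. The special points off $C$ contribute $\phi^{-e(S\setminus C)}$. The semistable model of Lemma \ref{lem:periods} gives
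\begin{equation}\label{eq:euler}
e=e(Y_1)+e(Y_2)+6m=e(S\setminus C)+2m .
\end{equation}
Now apply \eqref{eq:RR}.
\end{proof}

\medskip
We turn to the modular anomaly of $\Phi_Q$, and start with an integral over the canonical system. For $a\in\Z^{2m}$, let $u_a(\omega)=\sum a_iz_i\in\Pic C$. This map is defined on the cover of $|K_C|$ that orders the zeros of $\omega$. Let $\zeta$ be the hyperplane class of $|K_C|$.

\begin{lemma}\label{lem:cones}
For $1\le j\le g$ we have
\[
\sum_ay^{\sum a_i}q^{\sum a_i^2/2}\int_{|K_C|}\zeta^{j-1}\,\frac{u_a^*\Theta^{g-j}}{(g-j)!}=\binom gj\,\vartheta^{2m}(\cD^2\log\vartheta)^{g-j}.
\]
\end{lemma}

\begin{proof}
Let $W$ be a product of symmetric powers of $C$, parametrizing effective divisors $A_n$ and $B_n$ for $n\geq0$. Map it to $\Pic C$ by $\sum(A_n-B_n)$. Give each point of $A_n$ the weight $yq^{n+1/2}$, and each point of $B_n$ the weight $y^{-1}q^{n+1/2}$.

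Restricting $\omega$ to these divisors defines a section of $\Omega_W\otimes\cO(1)$ on $W\times|K_C|$. Its zero scheme is finite over $|K_C|$, so it has the expected dimension, and it is \'etale where $\omega$ has simple zeros. A point over such an $\omega$ records, for each zero, which of the $A_n$ and $B_n$ contain it. By \eqref{eq:triple}, the choices at one zero have the generating function $\vartheta/\phi$. So, with $k=g-j$, the left side of the lemma equals
\[
\phi^{2m}\sum_W(\text{weight of }W)\int_Wc_{\dim W-k}(\Omega_W)\,\frac{\Theta^k}{k!}.
\]
The spaces $W$, with the signs $(-1)^{\dim W}$, are the labelled configurations for $Z$. By Lemma \ref{lem:mac}, the sum over $W$ is $(-1)^k\binom gkZ^{-2m}(\cD^2\log Z)^k$, as required.
\end{proof}

Near a reducible member, $P$ is trivialized by the coordinates $x^i$. Any positive matrix $V$ and antisymmetric matrix of one-forms $\gamma$ define a metric connection by $\Gamma V=\gamma-\frac12dV$, and so a Thom form \eqref{eq:MQ}. Let $\ol U$ be its integral over all translations in $x$.

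\begin{lemma}\label{lem:avg}
We have $\ol U=\sum_I\pm\Pf(d\gamma_I)\,dx^{I^c}$. For the Kudla--Millson form, $V=G/(4\pi v)$ and $\gamma=\beta/(4\pi v)$, where $\beta^{ik}=\frac12\bigl((f^i,df^k)-(f^k,df^i)\bigr)$.
\end{lemma}

\begin{proof}
By Wick's formula, averaging \eqref{eq:MQ} replaces $dx+\Gamma x$ by $dx$, and $\mathsf RV$ by $\mathsf RV+\Gamma V\Gamma^t$. Since $dV=-\Gamma V-V\Gamma^t$, the latter is $d(\Gamma V)=d\gamma$. The $f^i$ form the dual frame, so the projection connection has $(\Gamma G)^{ik}=-(df^i,f^k)$.
\end{proof}

\begin{prop}\label{prop:KM}
The function
\[
I_Q=\Phi_Q-\sum_{S\ \mathrm{reducible}}\ \sum_{\lambda\in\Pi^\sigma_S(Q)}q^{(Q^2-\lambda^2)/2}\,(\wh\Psi-\Psi)_{\lambda\cdot c}
\]
has the properties stated in Theorem \ref{thm:formula}.
\end{prop}

\begin{proof}
Remove the reducible members from $|\cL|$. For each of them, let $\Sigma$ be the unit sphere in $H^0(K_C)$. By Lemma \ref{lem:periods}(c), after a homotopy that does not change $\Phi_Q$, we may assume that the period map is piecewise smooth and is given on a collar $\Sigma\times[T_0,\infty)$ by
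\[
f^{2a-1}+if^{2a}=\Xi_a(\omega)+T\,(j_{2a-1}+ij_{2a}).
\]
On the collar, $\beta$ and the $x(\lambda)$ with $\lambda\in J^\perp$ do not depend on $T$. We will show that $I_Q$ is the integral of $\cK_Q$ over this chain.

First we check convergence. By \eqref{eq:far}, the classes outside $J^\perp$ contribute terms that decay exponentially in $T$. For $\lambda\in J^\perp$, apply Poisson summation to the coset $\lambda+J$. As $V$ grows like $T$, the sum is $\lambda^*\ol U$ up to an exponentially small error. This form of degree $2g$ is pulled back from $\Sigma$, so it vanishes. The lattice $(J^\perp\cap L)/J$ is negative definite, so the sum of the errors over the cosets converges. Thus $\int\cK_Q$ converges absolutely, and it inherits the transformation laws of $\cK_Q$.

Now fix the exponent of $q$. Cut each collar at a large $T$, and attach two cylinders $\Sigma\times[0,1]$, along which the sections $x(\lambda)$ are constant. On the first cylinder, move $(V,\gamma)$ linearly to $(T/2\pi v,0)$. On the second, keep the flat connection and deform the Gaussian to a bump form concentrated near $s_0$. We obtain a Thom form whose support at the boundary is missed by all the sections $\lambda$. So the sum of its pull-backs integrates to the coefficient of $\Phi_Q$. Hence $\Phi_Q-\int\cK_Q$ is the limit of the integrals over the cylinders as $T\to\infty$.

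Again only $J^\perp$ contributes to the limit. For $\lambda\in J^\perp$, the section $x(\lambda)$ factors through $|K_C|$, which has real dimension $2g-2$. So the second cylinder contributes zero. On the first, Poisson summation and Lemma \ref{lem:avg} leave, for each class in $J^\perp/J$, the integral
\begin{equation}\label{eq:cyl}
\int_{[0,1]\times\Sigma}\ \sum_I\pm\Pf\bigl(d(r\gamma)_I\bigr)\,dx(\lambda)^{I^c}.
\end{equation}
Here $r\in[0,1]$ increases away from the reducible member, so it is oriented like $|b|$.

Let $\theta$ be the connection form of the Hopf fibration $\Sigma\to|K_C|$, with fiber integral one and $d\theta=\zeta$. Let $\Omega$ be the antisymmetric matrix with $\Omega^{2a-1,2a}=1$ and no other entries above the diagonal. By Lemma \ref{lem:periods}(c), $\beta$ is invariant under the circle, and $\beta+\theta\,\Omega$ is pulled back from $|K_C|$. Put $\kappa=-1/(4\pi v)$. Then $\gamma$ has fiber integral $\kappa\Omega$, and $d\gamma$ is cohomologous on $|K_C|$ to $\kappa\zeta\Omega$. Integrating over $r$ and over the circle, we find that \eqref{eq:cyl} equals
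\[
\sum_{j=1}^g\kappa^j\int_{|K_C|}\zeta^{j-1}\,\frac{x(\lambda)^*\Theta^{g-j}}{(g-j)!}.
\]

By Lemma \ref{lem:periods}(a), the classes in $J^\perp/J$ that project to $Q$ are represented by the pairs $(\lambda,a)$ with $\lambda\in\Pi_S^\sigma(Q)$ and $\sum a_i=\lambda\cdot c$. By part (b), their periods are translates of $-u_a$. By Lemma \ref{lem:cones}, the sum over $a$ is the coefficient of $y^{\lambda\cdot c}$ in
\[
\sum_{j\geq1}\binom gj\kappa^j\,\vartheta^{2m}(\cD^2\log\vartheta)^{g-j}=\wh\Psi-\Psi .
\]
So $I_Q=\int\cK_Q$, and this integral depends neither on $\sigma$ nor on $s$.
\end{proof}

Theorem \ref{thm:formula} follows at once from Propositions \ref{prop:split}, \ref{prop:vertical} and \ref{prop:KM}.

\medskip
To prove Theorem \ref{thm:main}, it remains to complete the coefficients $\wh\Psi_d$. This is the situation of \cite[\S8]{DMZ}; we give the short computation in our normalization.

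\begin{lemma}\label{lem:mock}
For $|d|\le m$ put
\[
\psi_d=q^{-d^2/4m}\,\wh\Psi_d+\eta^{6m}\sum_{\delta\equiv d+m\ (2m)}(-1)^\delta R(\delta)\,q^{-\delta^2/4m}.
\]
Then $\psi_d$ depends only on $d$ modulo $2m$, and
\[
\psi_d(-1/\tau)=\frac{(-1)^g(-i\tau)^{m+2g-1/2}}{\sqrt{2m}}\sum_{d'\ (2m)}\ee\Bigl(\frac{dd'}{2m}\Bigr)\psi_{d'}(\tau).
\]
\end{lemma}

\begin{proof}
Write $z=x+it$ and $\theta_{m,d}=\sum_{n\equiv d\,(2m)}q^{n^2/4m}y^n$. Consider
\[
\sqrt{4m/v}\int_{\C/(\Z+\tau\Z)}\wh\Psi\;\ol{\theta_{m,d}}\;e^{-4\pi mt^2/v}\,dx\,dt,
\]
as a principal value with respect to small discs around the pole. By \eqref{eq:Psi} and the transformation law of $\theta_{m,d}$, it has the stated properties. We show that it equals $\psi_d$.

Unfolding turns it into the integral of $q^{-d^2/4m}y^{-d}\wh\Psi$ over $0\le x\le1$ and $t\in\R$, against the Gaussian probability density
\[
\varrho(t)=\sqrt{4m/v}\,\exp\bigl(-4\pi m(t+dv/2m)^2/v\bigr).
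\]
The center of $\varrho$ lies in $|t|\le v/2$. The poles are at $z=\frac12+k\tau$ with $k\in\Z+\frac12$. Put $u=z-\frac12-k\tau$ and $\delta=d+2mk$. Near such a pole, $\vartheta=\pm q^{-k^2/2}\ee(-ku)\,\eta^3\,2\pi iu\,(1+O(u^2))$. Since $\delta\equiv d+g-1$ modulo $2$, we get
\[
q^{-d^2/4m}y^{-d}\,\wh\Psi=(-1)^{\delta+1}\eta^{6m}q^{-\delta^2/4m}\,\frac{\ee(-\delta u)}{(2\pi iu)^2}+O(1).
\]

Integrate over $x$ first. For $|t|<v/2$ the result is $q^{-d^2/4m}\wh\Psi_d$. When $t$ passes the pole, moving away from the center, the result jumps by $|\delta|$ times $(-1)^{\delta+1}\eta^{6m}q^{-\delta^2/4m}$. The Gaussian mass beyond the pole is $\frac12\operatorname{erfc}(|\delta|\sqrt{\pi v/m})$. Also, the principal value differs from the iterated integral, because the integral of $u^{-2}$ over a thin horizontal strip minus the inscribed disc is $\pi$. This adds $-\varrho(kv)/4\pi$ times the same factor. The two contributions add up to
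\[
\frac{|\delta|}2\operatorname{erfc}\bigl(|\delta|\sqrt{\pi v/m}\bigr)-\frac1{2\pi}\sqrt{\frac mv}\,e^{-\pi\delta^2v/m}=-R(\delta),
\]
which proves the lemma.
\end{proof}

Let us prove Theorem \ref{thm:main}.

\begin{proof}
Let $S$ be a reducible member. The lattice $\Pi_S/\mathrm{torsion}$ is unimodular, with two positive directions. It contains the orthogonal sum $\Lambda\oplus\Z c$, whose complement is negative definite of rank $r'=e(Y_1)+e(Y_2)-5-\rho$. Let $\lambda'$ be the projection of $\lambda$ to this complement, so that $\lambda^2=Q^2+d^2/2m+\lambda'^2$ with $d=\lambda\cdot c$. Put
\[
\Theta_{Q,d}=\sum_\lambda q^{-\lambda'^2/2},
\]
summed over the $\lambda\in\Pi_S-D/2$ with image $Q$ and $\lambda\cdot c=d$. This depends only on $Q$ modulo $\Lambda$ and $d$ modulo $2m$. By Poisson summation,
\[
\Theta_{Q,d}(-1/\tau)=\frac{(-i\tau)^{r'/2}}{\sqrt{2m\,|\Lambda^\vee/\Lambda|}}\sum_{Q',d'}\ee\Bigl(-(Q-\tfrac D2)\cdot(Q'-\tfrac D2)-\frac{dd'}{2m}\Bigr)\Theta_{Q',d'}(\tau).
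\]
Together with Lemma \ref{lem:mock} and \eqref{eq:euler}, this shows that $\eta^{-e}\sum_{d\,(2m)}\psi_d\,\Theta_{Q,d}$ obeys the second law of the theorem.

For the attractor condition the stable classes have $|d|\le m$. So the first term of $\psi_d$ gives the contribution of $S$ to Theorem \ref{thm:formula}. In the second term, replace $\lambda$ by $\lambda+kc$ with $k\in\Z+\frac12$. As $D|_{Y_i}=K_{Y_i}+C$, these classes run once over the pairs $\lambda_i\in\Pic Y_i-\frac12K_{Y_i}$ with image $Q$, and $(\lambda+kc)\cdot c=\delta$. By \eqref{eq:euler}, the second term therefore gives the contribution of $S$ to $\wh h_Q-h_Q$. Hence
\[
\eta^e\,\wh h_Q=I_Q+\sum_{S\ \mathrm{reducible}}\ \sum_{d\ (2m)}\psi_d\,\Theta_{Q,d},
\]
which proves the second law and the dependence on $Q$ modulo $\Lambda$. The first law holds because $N\equiv c_2(X)\cdot\ch_1/24$ modulo $1$ by Riemann--Roch, for sheaves on $S$ and on the $Y_i$ alike.
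\end{proof}

Let us prove Corollary \ref{cor:ex}.

\begin{proof}
The invariant forms include all $x_i^3y_j^3$. So they have no base point, and a general one defines a smooth threefold $\wt X$ that avoids the nine fixed points. The action preserves the volume form. The members of $|\cL|$ are cut out by
\[
V_a=\{a_0x_0y_0+a_1x_1y_2+a_2x_2y_1=0\}.
\]

If only one $a_i$ is nonzero, Bertini's theorem shows that the member is a transversal union of two smooth surfaces, of classes $(1,0)$ and $(0,1)$. Each is the free quotient of a surface of bidegree $(3,3)$ in $\bP^1\times\bP^2$, which has $H^1(\cO)=0$ and $\chi(\cO)=3$. So each has $H^1(\cO)=H^2(\cO)=0$.

For the other $a$, the threefold $V_a$ is smooth away from the fixed points. We claim that the invariant forms separate $2$-jets along the torus orbits of dimension $4$ and $3$ in $\bP^2\times\bP^2$, and $1$-jets at all other points that are not fixed.

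Granting this, count dimensions. The pairs $(a,p)$ with $p\in V_a$ form a family of dimension at most $5$ over the large orbits, and at most $3$ over the others. For $\wt X\cap V_a$, being singular at $p$ imposes $4$ conditions. Having Hessian corank at least one imposes $5$, and corank at least two imposes $7$. So for general $\wt X$ the general member is smooth, no singular point has corank two or more, and only finitely many have corank one. All singular points are therefore isolated and of type $A$.

To prove the claim, view the ten cubic monomials as lattice points of a triangle. They fall into three classes by weight: the vertices with the center, and two triangles inscribed in a regular hexagon. Each class spans the plane affinely. A quadratic polynomial that is constant on each class is constant. Indeed, write its non-radial part as $\operatorname{Re}(\mu u+\mu'\bar u^2)$ in a complex coordinate $u$ at the center. The two triangles force $\mu u+\mu'\bar u^2=0$ at opposite vertices of the hexagon, so $\mu=\mu'=0$, and the first class then kills the radial part.

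On the open orbit, we need that no quadratic polynomial in the exponents of $x$ and $y$ vanishes on all invariant monomials. Such a polynomial has no mixed term, because the classes span. Its two remaining parts are constant on classes, so it is zero. On the orbit $x_2=0$, the same argument applies to the monomials free of $x_2$, whose $x$-parts are four points on a line. The exponents of the monomials linear in $x_2$ span affinely, and monomials quadratic in $x_2$ exist. This gives the $2$-jets, and the other orbits of dimension $3$ are symmetric to this one.

On the smaller orbits, the monomials $x_i^3y_j^3$ give the value and the derivatives along the orbit. If $x$ has exactly one zero coordinate, some $x_0x_1x_2y_j^3$ gives the normal derivative. If $x$ is a vertex, say $x_1=x_2=0$, then $y$ is not, so there are cubic monomials in $y$ of every weight that do not vanish at $y$. Their products with $x_0^2x_1$ and $x_0^2x_2$ give the normal derivatives. The same holds with $x$ and $y$ exchanged. So $|\cL|$ is mild, and $\rho=2$.
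\end{proof}

\end{document}
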